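# Semiclassical measures on hyperbolic manifolds have more than half the maximal entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every semiclassical measure on a compact hyperbolic manifold of dimension $d+1$ has entropy at least $d/2+\varepsilon_d$, where $\varepsilon_d>0$ depends only on $d$. This improves the Anantharaman–Nonnenmacher bound, whose analogue for quantum cat maps is sharp, and proves a conjecture stated by Dyatlov. The main ingredient is a new fractal uncertainty principle on spheres of every dimension.

## 1. Introduction

Zelditch [Z2] proved that almost all eigenfunctions of a quantized ergodic symplectic map equidistribute, and treated quantized toral automorphisms ("cat maps") as the basic linear model. Here, as for the Laplacian, the central remaining question is what the exceptional eigenfunctions can do.

Let $M$ be a compact connected manifold of curvature $-1$ and dimension $d+1\ge2$. A *semiclassical measure* is a probability measure $\mu$ on $S^*M\simeq SM$ such that
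$$\langle \operatorname{Op}_{1/\lambda}(F)u,u\rangle\to\int F\,d\mu$$
for all symbols $F$, along a sequence of normalized eigenfunctions with $-\Delta u=(d^2/4+\lambda^2)u$ and $\lambda\to\infty$. It is invariant under the geodesic flow. The quantum unique ergodicity (QUE) conjecture [RS] says that $\mu$ is the Liouville measure. Equivalently, its Kolmogorov–Sinai entropy $h_{KS}(\mu)$ has the maximal value $d$.

**Previous results.** Anantharaman [A] proved $h_{KS}(\mu)>0$, and Anantharaman and Nonnenmacher [AN] proved
$$h_{KS}(\mu)\ge d/2. \tag{1}$$
For cat maps, half the maximal entropy is attained: Faure, Nonnenmacher and De Bièvre [FND] constructed limits with half their mass on a periodic orbit. Dyatlov [D, §4.1] conjectures that (1) is strict on every compact hyperbolic manifold, and calls this "an important milestone on the way to Quantum Unique Ergodicity".

QUE is known for Hecke eigenfunctions on compact arithmetic surfaces [L]. The theorems of [DJ, KM] restrict the support of $\mu$ but do not improve (1). See [No] for a recent survey.

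**Theorem A.** *For every $d\ge1$ there is $\varepsilon_d>0$ such that every semiclassical measure on every compact hyperbolic $(d+1)$-manifold satisfies*
$$h_{KS}(\mu)\ge d/2+\varepsilon_d .$$

Since entropy is affine, the union of all closed geodesics has $\mu$-mass at most $1/2-\varepsilon_d/d$. The cat map example therefore has no analogue on any compact hyperbolic manifold. Similarly, in a hyperbolic 3-manifold, the vectors tangent to closed totally geodesic surfaces have mass at most $1-\varepsilon_2$. For these, (1) gives no bound.

To state the analytic result, let $N_r(X)$ be the least number of balls of radius $r$ covering $X$. For separated Borel sets $X,Y\subset S^d$, let $T(X,Y)$ be the norm of the operator $L^2(X)\to L^2(Y)$ with kernel
$$h^{-d/2}|x-y|^{-d+2i/h}.$$
The Hilbert–Schmidt bound gives
$$T(X,Y)^2\lesssim h^{-d}|X||Y|\lesssim h^dN_h(X)N_h(Y). \tag{2}$$

**Theorem B.** *For every $d\ge1$ and $\kappa\in(0,1)$ there is $\varepsilon>0$ such that the following holds for all small $h$. Suppose that $X,Y\subset S^d$ satisfy $\operatorname{dist}(X,Y)\ge\kappa$ and*
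$$N_h(X\cap B_r)\le r^\kappa h^{-s},\qquad N_h(Y\cap B_r)\le r^\kappa h^{-s'} \tag{3}$$
*for all balls $B_r$ of radius $r\in[h,1]$, where $s+s'\le d+\varepsilon$. Then $T(X,Y)\le h^\varepsilon$.*

For the Fourier transform this statement is false, because of Dirac combs and, when $d\ge2$, pairs of orthogonal subspaces. The higher-dimensional uncertainty principles of [CT, BLT, C] assume regularity or porosity, with hypotheses that exclude such pairs. Theorem B makes no such assumptions.

**What is new.** In dimension one, Cohen and Dyatlov [CD1] recently proved an uncertainty principle of this kind for nonlinear phases. The bibliography of [CD2] also lists a work entitled *Entropy of semiclassical measures for hyperbolic surfaces*, which I have not seen. I therefore claim no priority for $d=1$. For $d\ge2$, both theorems are new to my knowledge, and (1) was the best general bound. The proof covers all $d\ge1$ and does not use [CD1]. It does not give an explicit value of $\varepsilon_d$.

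**Method.** If Theorem B fails, small pieces of $X$ resemble additive groups that are almost invariant under many conformal matrices. A sum-product theorem then forces $X$ and $Y$, at coarse scales, to fill the subsphere they span. Differences of the conformal matrices carry this property of $X$ down to fine scales, where it is incompatible with the coarse structure of $Y$. Theorem A follows by applying Theorem B to the possible pasts and futures of a geodesic.

Additive energy was brought to this operator by Dyatlov and Zahl [DZ], and sum-product estimates by Bourgain and Dyatlov [BD]. Playing the past against the future goes back to [FN, AN, Br]. Section 4 uses a variant of the microlocal lifts of [Z1, SV].

## 2. Conventions and tools

We prove Theorem B by contradiction, along a sequence $h\to0$. In §§2–3, sets, points, measures and matrices depend on the index of this sequence, while exponents such as $a,w,t,\tau$ are fixed. Fix a non-principal ultrafilter on the index set. Limits are taken along it, and each assertion holds for a set of indices belonging to it.

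Write $A\lesssim B$ if $A\le CB$ with $C$ fixed. Write $A\lessapprox B$ if $A\le h^{-c}B$ for every fixed $c>0$, and $A\approx B$ if $A\lessapprox B\lessapprox A$. Call $A$ *negligible* if $|A|\le h^c$ for some fixed $c>0$. The ultrafilter ensures that either $A$ is negligible or $|A|\gtrapprox1$. A subset of a probability space is *large* if its measure is $\gtrapprox1$.

Estimates over a family are always uniform. An estimate proved for every sequence of members is automatically uniform, since we may choose a nearly worst member for each index. We often use the following fact: if $0\le F\lessapprox1$ and $\mathbb EF\gtrapprox1$, then $F\gtrapprox1$ on a large set.

In this section, all sets and measures lie in a fixed ball of $\mathbb R^d$. For a scale $\rho\in(0,1)$, put $\mathcal E(\theta)=\sum_Q\theta(Q)^2$, where $Q$ runs over the grid cubes of side $\rho$.

**Lemma 1 (large sieve).** *For probability measures $\theta$ and $V$,*
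$$\int|\hat\theta(\xi/\rho)|^2\,dV(\xi)\lesssim\rho^{-d}\,\mathcal E(\theta)\sup_QV(Q).$$

*Proof.* Take $\psi\in C_c^\infty$ with $|\hat\psi|\ge1$ on the fixed ball, and let $\theta_\rho=\theta*\rho^{-d}\psi(\cdot/\rho)$. Then $|\hat\theta(\xi/\rho)|\le|\hat\theta_\rho(\xi/\rho)|$ on $\operatorname{supp}V$. By the Sobolev inequality, the sum of $\sup|\hat\theta_\rho|^2$ over the unit grid cubes is
$$\lesssim\|\hat\theta_\rho\|_{H^d}^2\lesssim\|\theta_\rho\|_2^2\lesssim\rho^{-d}\mathcal E(\theta).\qquad\square$$

Write $A\prec B$ if $A$ is covered by $\lessapprox1$ translates of the $\rho$-neighbourhood of $B$. This relation is transitive and is compatible with sums and bounded linear maps. Given $N$, write $U\sim U'$ if
$$N_\rho(U)\approx N_\rho(U')\approx N_\rho(U-U')\approx N .$$
The following standard facts are obtained from [TV, Chapter 2] by rounding to $\rho\mathbb Z^d$.

* **(S1)** (Ruzsa triangle inequality.) The relation $\sim$ is symmetric and transitive. In particular, if $U\sim U$, $U'\sim U'$ and $N_\rho(U\cap U')\approx N$, then $U\sim U\cap U'\sim U'$.
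* **(S2)** (Plünnecke–Ruzsa inequality and Ruzsa covering lemma.) If $U\sim U'$ and $H=U-U$, then $N_\rho(H)\approx N$, $H+H\prec H$ and $U'-U'\prec H$.
* **(S3)** (Balog–Szemerédi–Gowers theorem.) Suppose $N_\rho(A)\approx N_\rho(A')\approx N$. Let $\theta,\theta'$ be probability measures on $A,A'$ giving mass $\lessapprox1/N$ to each $\rho$-ball. If $\mathcal E(\theta*\theta')\gtrapprox1/N$, then there are $U\subset A$ and $U'\subset A'$ with $U\sim U'$.

The one deep input is He's extension of Bourgain's discretized sum-product theorem to matrices acting on Euclidean space.

**Theorem (He [He]).** *Given $k\ge1$, $\kappa_1>0$ and $\alpha<k$, there is $c>0$ such that the following holds for small $\rho$. Let $\mathcal G\subset\operatorname{End}(\mathbb R^k)$ and $A\subset\mathbb R^k$ lie in the balls of radius $\rho^{-c}$ about $0$. Assume that:*

1. *$N_r(\mathcal G)\ge\rho^cr^{-\kappa_1}$ and $N_r(A)\ge\rho^cr^{-\kappa_1}$ for all $r\ge\rho$;*
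2. *$N_\rho(A)\le\rho^{-\alpha-c}$;*
3. *for each subspace $0\ne W\subsetneq\mathbb R^k$ there are $g\in\mathcal G$ and a unit vector $e\in W$ with $\operatorname{dist}(ge,W)\ge\rho^c$.*

*Then $N_\rho(A+A)+\max_{g\in\mathcal G}N_\rho(A+gA)\ge\rho^{-c}N_\rho(A)$.*

## 3. Proof of Theorem B

### Step 1. Extremal pairs

Suppose the theorem fails. Take counterexamples with $\varepsilon\to0$ and $h\to0$, and let $s,s'\ge0$ now denote the limits of their exponents, so that $s+s'\le d$. Call a pair $(X,Y)$ *extremal* if $\operatorname{dist}(X,Y)\ge\kappa$, $T(X,Y)\gtrapprox1$, and (3) holds with $\lessapprox$ in place of $\le$. The counterexamples form an extremal pair.

Let $\nu_X$ be normalized volume on $X$. By (2), every extremal pair satisfies
$$s+s'=d,\quad |X|\approx h^{d-s},\quad N_h(X)\approx h^{-s},\quad \nu_X(B_r)\lessapprox r^\kappa\ \ (r\ge h), \tag{4}$$
and likewise for $Y$. In particular, $|X||Y|\approx h^d$.

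**Lemma 2.** *If $(X,Y)$ is extremal, there is a large $X_0\subset X$ such that $(X',Y)$ is extremal for every large $X'\subset X_0$. The same holds with $X$ and $Y$ exchanged.*

*Proof.* Write $T=T(X,Y)$. The adjoint operator maps some unit vector of $L^2(Y)$ to a function $F$ with $\|F\|_{L^2(X)}\ge T/2$. Pointwise,
$$|F|\lesssim h^{-d/2}|Y|^{1/2}\approx|X|^{-1/2}.$$
Hence $X_0=\{|F|\ge T|X|^{-1/2}/4\}$ is large, and $\|F\|_{L^2(X')}\gtrapprox1$ for every large $X'\subset X_0$. $\square$

### Step 2. A normal form

Choose an extremal pair and a round sphere $\Sigma\subseteq S^d$ such that $X\cup Y$ lies within negligible distance of $\Sigma$. Make the choice so that $k=\dim\Sigma$ is as small as possible. By (4), $k\ge1$.

Since $\Sigma$ is connected, it contains a point at distance $\kappa/2$ from $X$, and hence at distance at least $\kappa/2$ from $Y$. Project stereographically from this point. Möbius maps $\phi$ satisfy
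$$|\phi x-\phi y|^2=|\phi'(x)||\phi'(y)||x-y|^2,$$
so $T(X,Y)$ is given by the same kernel in $\mathbb R^d$.

After an isometry, $X$ and $Y$ are uniformly bounded and separated subsets of $\mathbb R^d$. They lie within $h^\tau$ of $E=\mathbb R^k\times\{0\}$, for a fixed $\tau\in(0,1/2)$. A bar will denote orthogonal projection to $E$.

Let $\mathcal Q$ be the space of polynomials $\alpha|z|^2+\ell\cdot z+\alpha'$, with the Euclidean norm on coefficients. Using Lemma 2, first for $X$ and then for $Y$, we pass to an extremal pair with the following three properties.

**(P1)** *If $q\in\mathcal Q$ has $\|q\|\lessapprox1$ and is negligible on a large subset of $X$, then it is negligible on $X$. The same holds for $Y$.*

To arrange this, choose a large $X'\subset X_0$ and a subspace $L\subset\mathcal Q$ whose unit ball is negligible on $X'$, with $\dim L$ maximal. Suppose $q$ is negligible on a large subset of $X'$. Its component orthogonal to $L$ must have negligible norm, since otherwise we could enlarge $L$. Thus $q$ is negligible on $X'$. Replace $X$ by $X'$. Property (P1) is inherited by large subsets.

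For the next property, let $m=\lfloor\log\log(1/h)\rfloor$. For $a\in[0,1]$, let $h_a\approx h^a$ be the least power of $2$ that is at least $h^{\lfloor ma\rfloor/m}$. Let $\mathcal D_{a,b}$ be the dyadic partition into boxes of side $h_a$ along $E$ and side $h_b$ along $E^\perp$. There are at most $p=(m+1)^2$ such partitions.

**(P2)** *There is a function $f_X$ such that every cell of $\mathcal D_{a,b}$ meeting $X$ has $\nu_X$-measure $\approx h^{f_X(a,b)}$. The same holds for $Y$, with a function $f_Y$.*

To arrange this, discard the points lying in a cell of measure less than $h^{d+1}$. Their total measure is $o(1)$. By pigeonholing, there is a subset of measure $\eta\ge(C\log(1/h))^{-p}\approx1$ such that, for each partition $\mathcal D$, all cells meeting the subset have measure in one range $[b_{\mathcal D},2b_{\mathcal D}]$. Repeatedly delete its intersection with any cell in which its remaining measure is less than $\eta b_{\mathcal D}/(2p)$. At most $1/b_{\mathcal D}$ cells of $\mathcal D$ are involved, so the total loss is at most $\eta/2$. What remains is large and satisfies (P2).

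**(P3)** *Let $z_0\in E$ be bounded, let $\ell\in E$ have $|\ell|\approx1$, and let $|\alpha|\lessapprox1$. Then $q(z)=\ell\cdot(z-z_0)-\alpha|z-z_0|^2$ is not negligible on $X\cup Y$.*

This follows from minimality. We have $|\nabla q|^2=|\ell|^2-4\alpha q$, so points of $E$ where $q$ is negligible lie within negligible distance of $E\cap\{q=0\}$. This set is a sphere or plane of dimension $k-1$.

Write $f_X(a)=f_X(a,a)$. This function is nondecreasing and $d$-Lipschitz. By (4),
$$f_X(0)=0,\qquad f_X(1)=s,\qquad f_X(a)\ge\kappa a .$$
Since $X$ lies within $h^\tau$ of $E$, the function is $k$-Lipschitz on $[0,\tau]$, and $f_X(a,b)=f_X(a)$ for $b\le a\le\tau$. The same statements hold for $f_Y$, with $s'$ in place of $s$.

### Step 3. Duality between the scales of $X$ and $Y$

Let $\mathcal I(v)=v/|v|^2$. Its derivative is the symmetric conformal matrix
$$D(v)=|v|^{-2}R_v,\qquad R_v=1-2vv^{\mathsf T}/|v|^2 .$$
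The phase $\Phi(x,y)=\log|x-y|^2$ satisfies $\partial_x\partial_y\Phi=-2D(x-y)$. Put $D_{xy}=D(\bar x-\bar y)$. This matrix preserves $E$ and $E^\perp$.

Call $(a,w)$ a *window* if $0<w<\min(a,\,1-a-w,\,\tau)$. Given a window, partition $X$ by dyadic cubes $I$ of side $h_a$, and $Y$ by dyadic cubes $J$ of side $h_{1-a-w}$. Put
$$\rho=\frac{h}{2h_ah_{1-a-w}}\approx h^w,\qquad N=h^{f_X(a)-f_X(a+w)},\qquad N'=h^{f_Y(1-a-w)-f_Y(1-a)} .$$

For $x\in X\cap I$, let $\theta_x$ be $\nu_X$ conditioned on $I$ and rescaled to the unit cube. For $y\in Y\cap J$, let $V_y$ be the law of $(y_1-y_2)/h_{1-a-w}$, where $y_1,y_2$ are independent and uniform in $Y\cap J$. By (P2), a $\rho$-ball has $\theta_x$-mass $\lessapprox1/N$ and $V_y$-mass $\lessapprox1/N'$.

We claim that, for independent uniform $x\in X$ and $y\in Y$,
$$\mathbb E_{x,y}\int|\hat\theta_x(D_{xy}\xi/\rho)|^2\,dV_y(\xi)\gtrapprox1. \tag{5}$$

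Let $T_{IJ}$ be the blocks of our operator. Then $T(X,Y)^2\le\sum\|T_{IJ}\|^2$ and $\|T_{IJ}\|^4\le\operatorname{tr}\big((T_{IJ}^*T_{IJ})^2\big)$. The amplitude $|x-y|^{-d}$ is constant on $I\times J$ up to a negligible error. Since $|X||Y|\approx h^d$, the Cauchy–Schwarz inequality gives $\sum\nu_X(I)\nu_Y(J)Q_{IJ}\gtrapprox1$, where
$$Q_{IJ}=\mathbb E\exp\Big(\tfrac ih\big[\Phi(x_1,y_1)-\Phi(x_2,y_1)-\Phi(x_1,y_2)+\Phi(x_2,y_2)\big]\Big).$$
Here the four points are independent and uniform in $X\cap I$ and $Y\cap J$. Replacing the bracket by $-2(x_1-x_2)\cdot D_{xy}(y_1-y_2)$ changes the exponent by $O((h_a+h_{1-a-w}+h^\tau)/\rho)$, which is negligible. This proves (5).

By (5) and Lemma 1, $NN'\lessapprox\rho^{-d}$ for every window. Thus the continuous function
$$t\mapsto f_X(t)-f_Y(1-t)-d\cdot t$$
is nonincreasing on $[0,1]$. It equals $-s'$ at both endpoints, so it is constant. Therefore
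$$NN'\approx\rho^{-d}\quad\text{for every window.} \tag{6}$$

### Step 4. An approximate group with many symmetries

Let $N_{t,t'}(A)$ be the number of boxes of side $h^t$ along $E$ and $h^{t'}$ along $E^\perp$ needed to cover $A$.

**Lemma 3.** *For each window there are a point $x\in X$, a bounded set $H=-H\subset\mathbb R^d$, and a large set $\Omega\subset X\times Y\times Y$ with the following properties. Write $z^*=\mathcal I(\bar z-\bar x)$, and for $(x',y,y')\in\Omega$ put*
$$v=y^*-x'^*,\qquad v'=y'^*-x'^*,\qquad g=D(v)D(v')^{-1}.$$
*Then:*

(a) *$|\bar x'-\bar x|\approx|v|\approx|v'|\approx1$;*

(b) *$H+H\prec H$ and $gH\prec H$;*

(c) *$N_{t,t'}(H)\approx h^{f_X(a)-f_X(a+t,a+t')}$ for $0\le t'\le t\le w$.*

*Proof.* In (5), move $\mathbb E_x$ inside the integral and apply Cauchy–Schwarz in $(y,\xi)$. Lemma 1 and (6) then give
$$\mathbb E_{x,x',y}\,\mathcal E\big((D_{xy})_*\theta_x*(D_{x'y})_*\theta_{x'}\big)\gtrapprox1/N .$$
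Each term is $\lessapprox1/N$, so the terms are $\approx1/N$ on a large set of triples. By (4), we may also require $|\bar x-\bar x'|\gtrapprox1$ on this set. Fix $x$ for which the set $\Theta$ of corresponding pairs $(x',y)$ is large.

Put $L_{x'y}=D_{xy}^{-1}D_{x'y}$. These matrices and their inverses are bounded. Let $A_x$ be a maximal $\rho$-separated subset of $\operatorname{supp}\theta_x$, depending only on the cube containing $x$. Then $\#A_x\approx N$. By (S3), for $(x',y)\in\Theta$ there are $U_{x'y}\subset A_x$ and $U'_{x'y}\subset A_{x'}$ with
$$U_{x'y}\sim L_{x'y}U'_{x'y}.$$
There are finitely many possible subsets, so they can be chosen measurably.

By Cauchy–Schwarz, two independently chosen sets $U_{x'y}$ have expected intersection $\gtrapprox N$. Hence we can fix one of them, called $U$, and shrink $\Theta$ to a large set on which $\#(U\cap U_{x'y})\approx N$. Applying Cauchy–Schwarz again,
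$$\mathbb E_{x',y,y'}\,1_\Theta(x',y)1_\Theta(x',y')\,\#(U'_{x'y}\cap U'_{x'y'})\gtrapprox N .$$
Let $\Omega$ be a large set on which the integrand is $\approx N$. On $\Omega$, (S1) gives
$$L_{x'y}^{-1}U\sim U'_{x'y}\sim U'_{x'y'}\sim L_{x'y'}^{-1}U .$$

Taking mixed derivatives of $\log|\mathcal Ip-\mathcal Ip'|=\log|p-p'|-\log|p|-\log|p'|$ gives
$$D(p)\,D(\mathcal Ip-\mathcal Ip')\,D(p')=D(p-p').$$
With $p=\bar y-\bar x$ and $p'=\bar x'-\bar x$, this says that $L_{x'y}=D(v)D(\bar x'-\bar x)$. Hence $L_{x'y}L_{x'y'}^{-1}=g$ and $U\sim gU$. Set $H=U-U$. Then (b) follows from (S2), and (a) follows from $|v|=|p-p'|/(|p||p'|)$.

Let $n_0$ be the right side of (c). By (P2), $A_x$ is covered by $\lessapprox n_0$ boxes of the given shape, and each such box contains $\lessapprox N/n_0$ of its points. Consequently $N_{t,t'}(H)\ge N_{t,t'}(U)\gtrapprox n_0$, and some box contains $\gtrapprox N/n_0$ points of $U$. Translating these points by elements of $H$ gives
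$$N_{t,t'}(H)\,N/n_0\lessapprox N_\rho(H+U)\lessapprox N .$$
This proves (c). $\square$

### Step 5. Both sets fill $E$ at coarse scales

**Lemma 4.** *Let $\mathcal G$ consist of the restrictions to $E$ of the matrices $g$ in Lemma 3. Then $N_r(\mathcal G)\gtrapprox r^{-\kappa}$ for $r\ge\rho$. Moreover, there is no subspace $0\ne W\subsetneq E$ such that $\operatorname{dist}(ge,W)$ is negligible for all $g\in\mathcal G$ and all unit vectors $e\in W$.*

*Proof.* Let $\eta$ be the measure of $\Omega$. Let $\Omega'$ be the set of pairs $(x',y')$ whose fibre $\{y:(x',y,y')\in\Omega\}$ has measure at least $\eta/2$. Then $\Omega'$ has measure at least $\eta/2$.

Fix $(x',y')\in\Omega'$. The matrix $g|_E$ determines $|v|$ and $vv^{\mathsf T}$, and hence $\pm v$, with Lipschitz constants $\lessapprox1$. So the points $y$ for which $g|_E$ lies in a given $r$-ball are contained in two balls of radius $\lessapprox r$. By (4), they have measure $\lessapprox r^\kappa$. This proves the first claim.

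Suppose that a subspace $W$ as in the second claim exists. By (4), we can choose $y_1,y_2\in Y$ with $|y_1^*-y_2^*|\approx1$. Choose unit vectors $e\in W$ and $e'\in E\cap W^\perp$ whose span contains $y_1^*-y_2^*$. Define the alternating form
$$\omega(p,p')=(e'\cdot p)(e\cdot p')-(e\cdot p)(e'\cdot p').$$

The orthogonal matrix $R_vR_{v'}$ preserves $W$ up to a negligible error, and hence so does its inverse. Since
$$R_vR_{v'}-R_{v'}R_v=\frac{4\,v\cdot v'}{|v|^2|v'|^2}\big(vv'^{\mathsf T}-v'v^{\mathsf T}\big),$$
the product $(v\cdot v')\,\omega(v,v')$ is negligible on $\Omega$.

An affine function of $z^*$ can be written as
$$\ell\cdot z^*-\alpha=\frac{q(\bar z)}{|\bar z-\bar x|^2},\qquad q(z)=\ell\cdot(z-\bar x)-\alpha|z-\bar x|^2. \tag{7}$$
Thus (P1) for $Y$ applies to affine functions of $y^*$ with coefficients $\lessapprox1$.

For each $(x',y')\in\Omega'$, one of the factors $v\cdot v'$ and $\omega(v,v')$ is negligible for a large set of $y$. Both factors are affine in $y^*$, so that factor is negligible for all $y\in Y$. It cannot be the first, which equals $|v'|^2$ at $y=y'$. Hence it is the second.

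The second factor is also affine in $y'^*$. Let $X_1$ be the large set of $x'$ whose fibre in $\Omega'$ has measure at least $\eta/4$. Applying (P1) in the variable $y'$ shows that
$$\omega(y^*-x'^*,\,y'^*-x'^*)\ \text{ is negligible on }X_1\times Y\times Y. \tag{8}$$

Define $\ell\in E$ by $\ell\cdot p=\omega(y_1^*-y_2^*,p)$, and put $\alpha=\ell\cdot y_2^*$. Then $|\ell|\approx1$. By (8), $\ell\cdot x'^*-\alpha$ is negligible on $X_1$. For $y_3\in Y$, take any $x'\in X_1$ and put $v_j=y_j^*-x'^*$. Then
$$\ell\cdot y_3^*-\alpha=\omega(v_1-v_2,\,v_3-v_2),$$
which is also negligible by (8). So the polynomial $q$ in (7) is negligible on $X_1\cup Y$, and by (P1) on $X\cup Y$. This contradicts (P3). $\square$

We now show that
$$f_X(t)=f_Y(t)=kt\qquad(0\le t\le\tau). \tag{9}$$

Suppose that $0<a<\tau$ and that $f_X'(a)$ exists and is positive. Let $0<w<\min(a,\tau-a)$, so that $(a,w)$ is a window. There is $\kappa_1\in(0,\kappa]$ with $f_X(a+t)-f_X(a)\ge\kappa_1t$ for $0\le t\le w$. By Lemma 3(c), the projection $\bar H\subset E$ satisfies
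$$N_{h^t}(\bar H)\approx N_{t,0}(H)\approx h^{f_X(a)-f_X(a+t)}\qquad(0\le t\le w).$$

If $f_X(a+w)-f_X(a)<kw$, this estimate and Lemma 4 verify all the hypotheses of He's theorem for $\mathcal G$ and $\bar H$. Its conclusion contradicts Lemma 3(b), which gives $\bar H+\bar H\prec\bar H$ and $\bar H+g\bar H\prec\bar H$.

Hence $f_X$ has slope $k$ on $(a,\min(2a,\tau))$. By iteration, it has slope $k$ on $(a,\tau)$. Since $f_X$ is Lipschitz and $f_X(t)\ge\kappa t$, the point $a$ can be taken arbitrarily small. This proves (9) for $X$, and the proof for $Y$ is symmetric.

### Step 6. Passing to fine scales

Fix $t$ with $1/t\in\mathbb N$ and $4t<\tau$. Put
$$\phi(a)=f_X(a+t,a)-f_X(a).$$
This measures the size, at resolution $h^{a+t}$, of the projection to $E$ of a piece of $X$ of size $h^a$. By (9), $\phi(3t)=kt$. We claim that
$$\phi(a+t)\ge\phi(a)\quad\text{whenever $(a,2t)$ is a window.} \tag{10}$$

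Apply Lemma 3 to this window, and fix $(x',y')$ with a large fibre. Push forward the restriction of $\nu_Y$ to that fibre by $y\mapsto v$. The resulting measure on $E$ has mass $\gtrapprox1$ and is carried by a set of bounded diameter. By (9), it gives mass $\lessapprox r^k$ to balls of radius $r\ge h^\tau$.

Some ball of radius $h^t$ has mass $\gtrapprox h^{kt}$. For $t<t'\le\tau$, its intersection with a spherical shell of width $h^{t'}$ has mass
$$\lessapprox h^{-(k-1)(t'-t)}h^{kt'}=h^{kt+t'-t}.$$
So the ball contains two vectors $v_1,v_2$ coming from the fibre with $\big||v_1|-|v_2|\big|\gtrapprox h^t$.

Let $g_1,g_2$ be the corresponding matrices and put $S=g_1-g_2$. Then $\|S\|\lessapprox h^t$. Since $g_1$ and $g_2$ are conformal,
$$|Sz|\ge\big|\|g_1\|-\|g_2\|\big|\,|z|\gtrapprox h^t|z| .$$
Also, $S$ preserves $E$ and $E^\perp$, and $H+SH\prec H$ by Lemma 3(b). As $SH$ has diameter $\lessapprox h^t$, we obtain
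$$N_{2t,t}(H)\gtrapprox N_{2t,t}(H+SH)\gtrapprox N_{t,t}(H)\,N_{2t,t}(SH)\approx N_{t,t}(H)\,N_{t,0}(H).$$
By Lemma 3(c), this is (10).

Apply (10) with $a=3t,4t,\dots,1-5t$. It gives $\phi(1-4t)\ge kt$.

Finally, consider (5) for the window $(1-4t,t)$. On the support of $V_y$, the $E^\perp$-component of $\xi/\rho$ is $\lessapprox h^{\tau-4t}$, which is negligible. We may therefore replace both $V_y$ and $\theta_x$ by their projections to $E$. By (9) and (P2), these projections give masses $\lessapprox\rho^k$ and $\lessapprox h^{\phi(1-4t)}$, respectively, to each $\rho$-ball. Lemma 1, applied in $E$, yields
$$1\lessapprox h^{\phi(1-4t)}\le h^{kt}.$$
This contradiction proves Theorem B. $\blacksquare$

## 4. Eigenfunctions and Gaussians

From now on, limits are ordinary limits along a sequence of eigenfunctions $u$ with semiclassical measure $\mu$, and $h=1/\lambda$. Passing to a double cover preserves entropy, so we assume that $M$ is oriented.

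Let $G=SO_0(d+1,1)$ act by Möbius maps on $\mathbb R^d\cup\{\infty\}$, and let $K=SO(d+1)$. Write $M=\Gamma\backslash G/K$. The frame bundle is $Z=\Gamma\backslash G$, and $SM=Z/SO(d)$. We regard functions on $M$ and $SM$ as functions on $Z$.

Let $n_x$ be translation by $x$, let $\bar n_y=\mathcal In_y\mathcal I$, and let $a_t$ be dilation by $e^t$. The geodesic flow is $\varphi^t(z)=za_t$, and
$$n_xa_t=a_tn_{e^{-t}x},\qquad \bar n_ya_t=a_t\bar n_{e^ty}. \tag{11}$$
Denote the generators of these subgroups by $\mathsf N_j$, $\bar{\mathsf N}_j$ and $\mathsf A$.

The eigenfunction $u$ generates a spherical principal series representation. Thus there is an isometry $\iota:L^2(\mathbb R^d)\to L^2(Z)$ that sends a $K$-fixed unit vector to $u$ and satisfies $\iota(\pi_\lambda(g)v)(z)=\iota v(zg)$. Here
$$\pi_\lambda(n_y)v(x)=v(x-y),\qquad \pi_\lambda(a_t)v(x)=e^{(i\lambda-d/2)t}v(e^{-t}x),$$
$$\pi_\lambda(\bar n_y)v(x)=P(x,y)^{i\lambda-d/2}\,v\Big(\frac{x-|x|^2y}{P(x,y)}\Big),\qquad P(x,y)=1-2x\cdot y+|x|^2|y|^2 .$$

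Let $\gamma_\delta(x)=(\pi\delta^2)^{-d/4}e^{-|x|^2/2\delta^2}$, and define probability measures $m_\delta=|\iota\gamma_\delta|^2dz$ on $Z$. Since $\pi_\lambda(a_t)\gamma_\delta=e^{i\lambda t}\gamma_{e^t\delta}$,
$$\int F\circ\varphi^t\,dm_\delta=\int F\,dm_{e^{-t}\delta}. \tag{12}$$

**Lemma 5.** *For real Lipschitz $F$ on $Z$ and $0<\delta_1\le\delta_2$,*
$$\Big|\int F\,d(m_{\delta_2}-m_{\delta_1})\Big|\lesssim\delta_2\max_j\|\mathsf N_jF\|_\infty+\frac{\max_j\|\bar{\mathsf N}_jF\|_\infty}{\lambda\delta_1}+\frac{\log(\delta_2/\delta_1)}{\lambda}\|F\|_\infty .$$

*Proof.* Put $B(v,v')=\langle F\iota v,\iota v'\rangle$. For $\mathsf V$ in the Lie algebra, integration by parts gives
$$|B(\mathsf Vv,v')+B(v,\mathsf Vv')|\le\|\mathsf VF\|_\infty\|v\|\|v'\| .$$
In the variable $s=x/\delta$, the generators act by
$$\delta\mathsf N_j=-\partial_{s_j},\qquad \frac{\bar{\mathsf N}_j}{2\lambda\delta}=-is_j+\frac{s_j(d+2s\cdot\nabla_s)-|s|^2\partial_{s_j}}{2\lambda}. \tag{13}$$
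Write $\gamma=\gamma_\delta$, and take $v=s_j\gamma$ and $v'=\gamma$. We obtain
$$B((1-s_j^2)\gamma,\gamma)-B(s_j\gamma,s_j\gamma)=O(\delta\|\mathsf N_jF\|_\infty),$$
$$B(s_j^2\gamma,\gamma)-B(s_j\gamma,s_j\gamma)=O\big((\lambda\delta)^{-1}\|\bar{\mathsf N}_jF\|_\infty+\lambda^{-1}\|F\|_\infty\big).$$
Subtracting these estimates bounds
$$\delta\,\partial_\delta B(\gamma,\gamma)=\operatorname{Re}\sum_jB((2s_j^2-1)\gamma,\gamma).$$
Now integrate against $d\delta/\delta$. $\square$

**Lemma 6.** *For continuous $F$ on $SM$, we have $\int F\,dm_{\lambda^{-1/2}}\to\int F\,d\mu$.*

*Proof.* By density and linearity, assume that $F$ is given by a smooth symmetric tensor of degree $q$. Let $F_{j_1\dots j_q}(z)$ be its components in the frame $z$. Let $\mathsf P_0=\mathsf A,\mathsf P_1,\dots,\mathsf P_d$ be the horizontal frame fields. For $j\ge1$, $\mathsf P_j$ is a linear combination of $\mathsf N_j$ and $\bar{\mathsf N}_j$. The operator
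$$\mathcal P=(i\lambda)^{-q}\sum F_{j_1\dots j_q}\mathsf P_{j_1}\cdots\mathsf P_{j_q}$$
commutes with $K$. On $M$, it is a semiclassical differential operator with principal symbol $F$. Hence $\langle\mathcal Pu,u\rangle\to\int F\,d\mu$.

Let $\gamma=\gamma_{\lambda^{-1/2}}$. In the variable $s$, the operators $\mathsf N_j$, $\bar{\mathsf N}_j$, $\mathsf A-i\lambda$ and the generators of $K$ have polynomial coefficients of size $O(\lambda^{1/2})$. Since $F_{0\dots0}=F$, it follows that
$$\langle\mathcal P\iota\gamma,\iota\gamma\rangle=\int F\,dm_{\lambda^{-1/2}}+o(1).$$

Realize $\pi_\lambda$ on $L^2(S^d)$, where $\mathsf A=(i\lambda-d/2)\cos\vartheta-\sin\vartheta\,\partial_\vartheta$ in terms of the polar angle $\vartheta$. Let $e_l$ be the real normalized zonal harmonics. For $d=1$, use instead the normalized exponentials $e^{il\vartheta}$, $l\in\mathbb Z$. Write $\gamma=\sum c_le_l$. The bound on the generators of $K$ gives $\sum l^{2r}|c_l|^2=O_r(\lambda^r)$ for each $r\in\mathbb N$.

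By Schur's lemma, $\iota^*\mathcal P\iota$ acts on the $K$-type of $e_l$ by a scalar $p_l$, and $p_0=\langle\mathcal Pu,u\rangle$. Moreover,
$$|p_l-p_{l+1}|\,|\langle\mathsf Ae_l,e_{l+1}\rangle|=|\langle[\mathsf A,\mathcal P]\iota e_l,\iota e_{l+1}\rangle|\lesssim(1+|l|/\lambda)^q .$$
The imaginary part of $\langle\mathsf Ae_l,e_{l+1}\rangle$ is $\lambda\langle\cos\vartheta\,e_l,e_{l+1}\rangle$. By the three-term recurrence for zonal harmonics, it has modulus $\gtrsim\lambda$, uniformly in $l$. Therefore
$$|\langle\mathcal P\iota\gamma,\iota\gamma\rangle-p_0|\lesssim\sum_l|c_l|^2\frac{|l|}\lambda\Big(1+\frac{|l|}\lambda\Big)^q\to0.\qquad\square$$

Now fix
$$\beta=\frac1{\log\lambda},\quad \delta=\frac1{2\lambda\beta},\quad m^+=m_\beta,\quad m^-=m_\delta,\quad n=\lfloor\log(\beta/\delta)\rfloor .$$
Then $e^{-n}=h^{1+o(1)}$. By (12) and Lemmas 5–6, for smooth $F$ on $SM$,
$$\max_{0\le j\le n}\Big|\int F\circ\varphi^{\pm j}\,dm^\pm-\int F\,d\mu\Big|\to0. \tag{14}$$

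Let $\mathbb B=\{|x|\le1/2\}\subset\mathbb R^d$, and define
$$\mathcal Kf(y)=c_\lambda1_{\mathbb B}(y)\int_{\mathbb B}P(x,y)^{i\lambda-d/2}f(x)\,dx,\qquad c_\lambda=\frac{|\Gamma(d/2+i\lambda)|}{\pi^{d/2}|\Gamma(i\lambda)|}=(1+o(1))\Big(\frac\lambda\pi\Big)^{d/2}.$$
We have $P(x,y)=|y|^2|x-\mathcal Iy|^2$, and the Fourier transform of $|x|^{2i\lambda-d}$ has constant modulus $1/c_\lambda$. Thus $\|\mathcal K\|\le1$.

The same identity shows that, for $X,Y\subset\mathbb B$,
$$\|1_Y\mathcal K1_X\|\lesssim T(X,\mathcal IY),$$
where the sets on the right are viewed in $S^d$ by stereographic projection. Both embeddings of $\mathbb B$ in $S^d$ are bi-Lipschitz, and their images are at distance at least $1$. Hence (2) and Theorem B apply to $1_Y\mathcal K1_X$.

**Proposition 7.** *Let $\mathcal U^\pm\subset Z$ be Borel sets, which may depend on $\lambda$. Define their slices by*
$$X_z=\{x\in\mathbb B:zn_x\in\mathcal U^-\},\qquad Y_z=\{y\in\mathbb B:z\bar n_y\in\mathcal U^+\}.$$
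*If $\sup_z\|1_{Y_z}\mathcal K1_{X_z}\|\to0$, then for every continuous $\chi\ge0$ on $SM$,*
$$\int_{\mathcal U^+}\chi\,dm^++\int_{\mathcal U^-}\chi\,dm^-\le\int\chi\,d\mu+o(1).$$

*Proof.* Define unit vectors in $L^2(Z\times\mathbb R^d)$ by
$$f^-(z,x)=\gamma_\beta(x)\,\iota\gamma_\delta(zn_x),\qquad f^+(z,y)=\gamma_\beta(y)\,\iota\gamma_\beta(z\bar n_y).$$
We first show that $\|f^+-\mathcal Kf^-\|\to0$. The functions $f^+$ and $\mathcal Kf^-$ are obtained by applying $\iota$, in the variable $x$, to
$$p(x,y)=\gamma_\beta(y)\,\pi_\lambda(\bar n_y)\gamma_\beta(x),$$
$$q(x,y)=c_\lambda1_{\mathbb B}(y)\int_{\mathbb B}P(w,y)^{i\lambda-d/2}\gamma_\beta(w)\gamma_\delta(x-w)\,dw .$$
Both $p$ and $q$ have norm at most $1$ in $L^2(\mathbb R^{2d})$.

Apply the unitary map that multiplies by $\beta^dP(x,y)^{-i\lambda}$ and substitutes $(x,y)=(\beta x',\beta y')$. The image of $p$ tends pointwise to $\gamma_1(x')\gamma_1(y')$. In $q$, substitute $w=x-\delta r$. Since $2\lambda\delta\beta=1$,
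$$\big(P(w,y)/P(x,y)\big)^{i\lambda}\to e^{ir\cdot y'}.$$
By dominated convergence, the image of $q$ tends pointwise to
$$(2\pi)^{-d/2}\gamma_1(x')\int e^{ir\cdot y'}\gamma_1(r)\,dr=\gamma_1(x')\gamma_1(y').$$
The common limit has norm $1$, so both convergences hold in $L^2$. This proves the claim.

Since $\|\mathcal K\|\le1$, the hypothesis gives $\|1_{Y_z}\mathcal Kf\|\le\|(1-1_{X_z})f\|+o(1)\|f\|$, uniformly in $z$ and $f$. Hence
$$\|1_{Y_z}\mathcal Kf\|^2+\|1_{X_z}f\|^2\le(1+o(1))\|f\|^2 .$$
Apply this to $f=f^-(z,\cdot)$, integrate against $\chi(z)\,dz$, and replace $\mathcal Kf^-$ by $f^+$. By invariance of $dz$, the first term becomes
$$\int_{\mathcal U^+}\int_{\mathbb B}\chi(z\bar n_{-y})\gamma_\beta(y)^2\,dy\,dm^+(z)=\int_{\mathcal U^+}\chi\,dm^++o(1).$$
The other two terms are treated in the same way, and $\int\chi\,dm^-\to\int\chi\,d\mu$ by (14). $\square$

## 5. Proof of Theorem A

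For a function $\sigma$ on $SM$, write $S_l^\pm=\sum_{j=0}^{l-1}\sigma\circ\varphi^{\pm j}$. We choose $\sigma$ so that these sums control the number of orbit segments.

**Lemma 8.** *For each $\eta>0$ there are a smooth function $\sigma>0$ on $SM$ and a constant $C$ such that:*

(a) *$\int\sigma\,d\mu\le h_{KS}(\mu)+2\eta$ and $\int\min(\sigma,1)\,d\mu\ge2/5$.*

(b) *For all $z\in Z$, integers $0\le l\le n$, reals $b$, and sets $B\subset\mathbb R^d$ of diameter at most $e^{-l}$,*
$$N_{e^{-n}}\{y\in B:(S_n^+-S_l^+)(z\bar n_y)\le b\}\le Ce^b .$$
*The same holds with $S^-$ and $n_y$ in place of $S^+$ and $\bar n_y$.*

*Proof.* Let $\operatorname{Pr}$ denote topological pressure for the time-one map. The entropy of this map is upper semicontinuous [Ne]. So by [W, Theorem 9.12] and approximation, there is a smooth $\psi$ with
$$\operatorname{Pr}(\psi)-\int\psi\,d\mu<h_{KS}(\mu)+\eta .$$
Put $\sigma_0=\operatorname{Pr}(\psi)-\psi+\eta$. By the variational principle, $\int\sigma_0\,d\nu\ge h_{KS}(\nu)+\eta$ for every invariant probability measure $\nu$.

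Let $\sigma=L^{-1}\sum_{j<L}\sigma_0\circ\varphi^j$. The first inequality in (a) holds for every $L$. For large $L$ we have $\sigma>0$, since otherwise a limit $\nu$ of empirical measures would satisfy $\int\sigma_0\,d\nu\le0$. Let $\mu_z$ be the ergodic components of $\mu$. Their entropies are at most $d$. By the ergodic theorem and (1),
$$\liminf_{L\to\infty}\int\min(\sigma,1)\,d\mu\ge\int\min(h_{KS}(\mu_z),1)\,d\mu(z)\ge\frac{h_{KS}(\mu)}d\ge\frac12 .$$
Thus (a) holds for large $L$.

By (11), it suffices to prove (b) when $l=0$ and $n\ge1$. Unstable horospheres are injectively immersed in $SM$. By compactness, there is $c>0$ such that $z$ and $z\bar n_y$ are more than $c$ apart in $SM$ whenever $e^{-1}\le|y|\le1$. By (11), an $e^{-n}$-separated subset of $B$ therefore gives an $(n,c)$-separated set of points $z\bar n_y$.

Since $\operatorname{Pr}(-\sigma)=-\eta<0$, the sum of $e^{-S_n^+}$ over any such set is bounded independently of $n$. This gives (b). The pressure for $\varphi^{-1}$ is the same, so the argument also applies to $S^-$. $\square$

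Fix such a $\sigma$. To obtain the factor $r^\kappa$ in (3), we must remove orbits whose initial sums are too small. Let $p=\lfloor n/4\rfloor$ and
$$\mathcal B^\pm=\{z:S_l^\pm(z)<l/40\text{ for some }1\le l\le p\}.$$
For large $n$, positivity of $\sigma$ gives
$$S_l^\pm\ge l/200\qquad(0\le l\le n)\quad\text{outside }\mathcal B^\pm. \tag{15}$$

**Lemma 9.** $\int_{\mathcal B^\pm}\sigma\,dm^\pm\le1/10+o(1)$.

*Proof.* We use the covering argument from the maximal ergodic theorem. Let $\psi:\mathbb R\to[0,1]$ be Lipschitz, equal to $1$ below $1/40$ and to $0$ above $1/20$. Put
$$F=\sigma\max_{1\le l\le p}\psi(S_l^+/l)\ \ge\ \sigma1_{\mathcal B^+}.$$
By (11), $\mathsf N_jF=O(1)$ and $\bar{\mathsf N}_jF=O(e^{n/4})$. By (12) and Lemma 5,
$$\int F\circ\varphi^j\,dm^+=\int F\,dm^++o(1)\quad\text{uniformly for }0\le j<p .$$

Fix $z$. Every $j<p$ with $F(\varphi^jz)>0$ begins an interval of some length $l\le p$ on which the sum of $\sigma$ along the orbit is at most $l/20$. Choosing such intervals greedily from the left covers all these $j$ by disjoint intervals in $[0,2p)$. Therefore
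$$\sum_{j<p}F(\varphi^jz)\le p/10.$$
Integrate against $m^+$ and divide by $p$. The proof for the other sign is symmetric. $\square$

Let $\varepsilon$ be given by Theorem B with $\kappa=1/200$. It depends only on $d$. Define
$$t^\pm=S_n^\pm/n,\qquad \tilde t^\pm=t^\pm-\varepsilon/2+\varepsilon1_{\mathcal B^\pm}.$$

**Lemma 10.** *Let $(r^+,r^-)$ be either $(t^+,t^-)$ or $(\tilde t^+,\tilde t^-)$. For every continuous $\chi\ge0$ on $SM$,*
$$\int\chi r^+dm^++\int\chi r^-dm^-\ge d\int\chi\,d\mu-o(1).$$

*Proof.* Fix $\alpha^\pm$ with $\alpha^++\alpha^-<d$, and let $\mathcal U^\pm=\{r^\pm\le\alpha^\pm\}$. We verify the hypothesis of Proposition 7.

For the first choice of $r^\pm$, Lemma 8(b) gives $N_h(X_z)N_h(Y_z)\le h^{-\alpha^+-\alpha^--o(1)}$. So (2) suffices.

For the second choice, split each slice into its parts inside and outside $\mathcal B^\pm$. Inside, $t^\pm\le\alpha^\pm-\varepsilon/2$. Outside, $t^\pm\le\alpha^\pm+\varepsilon/2$. Thus (2) again handles the three blocks of $1_{Y_z}\mathcal K1_{X_z}$ that involve an inside part.

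Let $X'_z,Y'_z$ be the outside parts. Given $r\in[h,1]$, apply Lemma 8(b) and (15) with the largest $l\le n$ such that $e^{-l}\ge\min(2r,1)$. Uniformly in $z$ and in the ball $B_r$,
$$N_h(X'_z\cap B_r)\le r^{1/200}h^{-\alpha^--\varepsilon/2-o(1)},\qquad N_h(Y'_z\cap B_r)\le r^{1/200}h^{-\alpha^+-\varepsilon/2-o(1)} .$$
The two exponents eventually have sum less than $d+\varepsilon$. By Theorem B, the remaining block has norm $O(h^\varepsilon)$.

Now fix $c<d$ and take $(\alpha^+,\alpha^-)=(\alpha,c-\alpha)$. Proposition 7 and (14) give, for every fixed $\alpha$,
$$\int_{\{c-r^-\ge\alpha\}}\chi\,dm^-\le\int_{\{r^+>\alpha\}}\chi\,dm^++o(1).$$
Integrate in $\alpha$ over a fixed interval containing the ranges of $r^+$ and $c-r^-$. By dominated convergence and (14),
$$\int\chi\,(c-r^-)\,dm^-\le\int\chi r^+dm^++o(1).$$
Since $c<d$ was arbitrary, the lemma follows. $\square$

Let $\chi=\min(\sigma,1)$. Apply Lemma 10 to $\tilde t^\pm$ with weight $\chi$, and to $t^\pm$ with weight $1-\chi$. Adding the two inequalities gives
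$$\int t^+dm^++\int t^-dm^-\ge d+\varepsilon\Big(\int\chi\,d\mu-\int_{\mathcal B^+}\chi\,dm^+-\int_{\mathcal B^-}\chi\,dm^-\Big)-o(1).$$
By (14), the left side tends to $2\int\sigma\,d\mu$. By Lemmas 8(a) and 9, the expression in parentheses is at least $\frac25-\frac1{10}-\frac1{10}-o(1)$. Hence
$$2h_{KS}(\mu)+4\eta\ge d+\varepsilon/5 .$$
Letting $\eta\to0$ proves Theorem A with $\varepsilon_d=\varepsilon/10$. $\blacksquare$

## References

[A] N. Anantharaman, *Entropy and the localization of eigenfunctions*, Ann. of Math. 168 (2008).

[AN] N. Anantharaman, S. Nonnenmacher, *Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold*, Ann. Inst. Fourier 57 (2007).

[BLT] A. Backus, J. Leng, Z. Tao, *The fractal uncertainty principle via Dolgopyat's method in higher dimensions*, arXiv:2302.11708.

[BD] J. Bourgain, S. Dyatlov, *Fourier dimension and spectral gaps for hyperbolic surfaces*, Geom. Funct. Anal. 27 (2017).

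[Br] S. Brooks, *On the entropy of quantum limits for 2-dimensional cat maps*, Comm. Math. Phys. 293 (2010).

[CT] L. Cladek, T. Tao, *Additive energy of regular measures in one and higher dimensions, and the fractal uncertainty principle*, arXiv:2012.02747.

[C] A. Cohen, *Fractal uncertainty in higher dimensions*, arXiv:2305.05022.

[CD1] A. Cohen, S. Dyatlov, *Nonlinear uncertainty principle*, arXiv:2610.37549.

[CD2] A. Cohen, S. Dyatlov, *A 1/64 spectral gap for surfaces with δ = 1/2*, arXiv:2609.30261.

[D] S. Dyatlov, *Macroscopic limits of chaotic eigenfunctions*, Proc. ICM 2022, vol. 5, 3704–3723; arXiv:2109.09053.

[DJ] S. Dyatlov, L. Jin, *Semiclassical measures on hyperbolic surfaces have full support*, Acta Math. 220 (2018).

[DZ] S. Dyatlov, J. Zahl, *Spectral gaps, additive energy, and a fractal uncertainty principle*, Geom. Funct. Anal. 26 (2016).

[FN] F. Faure, S. Nonnenmacher, *On the maximal scarring for quantum cat map eigenstates*, Comm. Math. Phys. 245 (2004).

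[FND] F. Faure, S. Nonnenmacher, S. De Bièvre, *Scarred eigenstates for quantum cat maps of minimal periods*, Comm. Math. Phys. 239 (2003).

[He] W. He, *Discretized sum-product estimates in matrix algebras*, J. Anal. Math. 139 (2019).

[KM] E. Kim, N. Miller, *Semiclassical measures on hyperbolic manifolds*, arXiv:2503.01528.

[L] E. Lindenstrauss, *Invariant measures and arithmetic quantum unique ergodicity*, Ann. of Math. 163 (2006).

[Ne] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[No] S. Nonnenmacher, *Quantum ergodicity and semiclassical measures: mathematical results*, arXiv:2606.12098.

[RS] Z. Rudnick, P. Sarnak, *The behaviour of eigenstates of arithmetic hyperbolic manifolds*, Comm. Math. Phys. 161 (1994).

[SV] L. Silberman, A. Venkatesh, *On quantum unique ergodicity for locally symmetric spaces*, Geom. Funct. Anal. 17 (2007).

[TV] T. Tao, V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.

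[W] P. Walters, *An Introduction to Ergodic Theory*, Springer, 1982.

[Z1] S. Zelditch, *Uniform distribution of eigenfunctions on compact hyperbolic surfaces*, Duke Math. J. 55 (1987).

[Z2] S. Zelditch, *Index and dynamics of quantized contact transformations*, Ann. Inst. Fourier 47 (1997).
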